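\documentclass[10pt,a4paper]{amsart}
\usepackage[hmargin=3cm,vmargin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}

\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem*{thmd}{Theorem D}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathds 1}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\RG}{\mathbf R\Gamma}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
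\DeclareMathOperator{\HH}{HH}
\DeclareMathOperator{\Nm}{Nm}

\title[The Hecke algebra of a complex reflection group]{The cohomology and the trace of the Hecke algebra of a complex reflection group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Hecke algebra of any finite complex reflection group has finitely generated cohomology, over every Noetherian ring and for all invertible parameters. This yields an exact criterion for the vanishing of its homology. On the way we prove the symmetrising trace conjecture of Brou\'e--Malle--Michel, and that these algebras are free over their parabolic subalgebras. The arguments rest on shortening curves in a sphere and do not use the classification of reflection groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $W$ be a finite group generated by complex reflections of a Hermitian space $V$, with $V^W=0$ and $r=\dim V\geq1$, and let $R$ be a commutative ring. Informally, an element of the Hecke algebra $\cH$ of $W$ is an $R$-linear combination of loops in $V/W$ that miss the reflecting hyperplanes. Loops are multiplied by concatenation, and winding $e$ times around a hyperplane of order $e$ may be traded for a fixed combination of smaller windings (see Definition~\ref{hecke}). Examples are the group algebra $RW$, and the Iwahori--Hecke and Ariki--Koike algebras with invertible parameters. Temperley--Lieb algebras arise as quotients in type $A$.

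An algebra map $\epsilon\colon\cH\to R$ defines a module $\one$, and hence homology groups
$$H_\star(\cH,\one)=\Tor^{\cH}_\star(\one,\one).$$
Work of Hepworth \cite{Hep}, Boyd--Hepworth \cite{BH} and Sroka \cite{Sro} explores how much of the homology theory of groups survives for algebras of this kind. For a finite group, the basic result that controls all degrees at once is the finite generation theorem of Evens and Venkov \cite{Eve,Ven}. Its proofs use a coproduct or a classifying space, and $\cH$ comes with neither. Our main result is that the theorem holds nevertheless.

\begin{thma}
Let $\cH$ be a Hecke algebra of a complex reflection group of rank $r$ over a Noetherian ring $R$. There are Hochschild classes $z_i\in\HH^{2i}(\cH)$, $1\leq i\leq r$, such that $\HH^\star(\cH,M)$ is a finitely generated $R[z_1,\dots,z_r]$-module for every finitely generated bimodule $M$.

In particular, $\HH^\star(\cH)$ is a finitely generated $R$-algebra. If $R$ is a field, then $\Ext^\star_\cH(N,N')$ is finitely generated over $R[z_1,\dots,z_r]$ for all finite-dimensional modules $N,N'$.
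\end{thma}

Over a field this is the condition (Fg), so the theory of support varieties of \cite{EHSST} applies to all of these algebras.
\medskip

\textsf{Previously known results.} Benson--Erdmann--Mikaelian \cite{BEM} computed $\Ext^\star_\cH(\one,\one)$ in type $A$ and characteristic zero. Linckelmann \cite{Lin} proved (Fg) in characteristic zero for type $A$, and for types $B$ and $D$ under restrictions on the parameters. Nakano--Xiang \cite{NX} developed support varieties in this setting and raised the prospect of a general finite generation theorem. These arguments reduce to tensor products of Brauer tree algebras. We know of no earlier theorem covering the Ariki--Koike algebras, or the non-real exceptional groups, even in characteristic zero.
\medskip

Theorem A determines when the homology vanishes. The \emph{Schur element} of $\epsilon$ is $s_\epsilon=\sum_b\epsilon(b)\epsilon(b^\vee)$, where $(b)$ and $(b^\vee)$ are dual bases for the trace in Theorem C below. For a group algebra it equals $|W|$.

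\begin{thmb}
Let $R$ be a field. Then $\sum_k\dim H_k(\cH,\one)\,t^k$ is a polynomial divided by $\prod_{i=1}^r(1-t^{2i})$. If $s_\epsilon\neq0$, then $H_\star(\cH,\one)=0$ for $\star>0$. If $s_\epsilon=0$, then there is an $i$ with $1\leq i\leq r$ such that
$$H_{2im}(\cH,\one)\neq0\quad\text{for all }m\geq0.$$
\end{thmb}

\begin{rem}
Temperley--Lieb algebras behave differently. On an odd number of strands their homology vanishes in positive degrees, whether or not $\one$ is projective \cite{Sro}. For the even case see \cite{BBRS}. For a Hecke algebra, vanishing in degrees $2,4,\dots,2r$ already forces $s_\epsilon\neq0$, which means that $\one$ is projective.
\end{rem}

The proof of Theorem A needs structural facts that are classical for Coxeter groups but have been conjectural for complex reflection groups. We prove them too. A linear form $\tau\colon\cH\to R$ is \emph{symmetrising} if $(a,b)\mapsto\tau(ab)$ is a symmetric perfect pairing. Let $B$ be the braid group of $W$ and $\varpi\in B$ the full twist.

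\begin{thmc}
Let $\cH$ be a Hecke algebra of $W$ over any commutative ring $R$.
\begin{enumerate}
\item There are lifts $T_w\in B$ of the elements $w\in W$, with $T_1=1$ and independent of the parameters, that form a basis of $\cH$. The form $\tau$ defined by $\tau(T_w)=\delta_{w,1}$ is symmetrising.
\item The algebra $\cH$ is free as a left and as a right module over the Hecke algebra of any parabolic subgroup, and $\tau$ restricts to the corresponding form of that algebra.
\item Let $R=\mathbb Z[u_{A,j}^{\pm1}]$, where the $u_{A,j}$ are the generic roots of the Hecke relations, and let $*$ be the involution inverting them. Then $\tau(\varpi)$ is a unit and
$$\tau(\beta^{-1})^*=\tau(\beta\varpi)/\tau(\varpi)\quad\text{for all }\beta\in B.$$
\end{enumerate}
\end{thmc}

Parts (1) and (3) establish the symmetrising trace conjecture of Brou\'e--Malle--Michel \cite[\S2]{BMM}. Symmetrising forms for the infinite series are due to Bremke--Malle and Malle--Mathas, see \cite{MM98}. The conjecture has been verified for a number of small exceptional groups, largely by computer, e.g.\ in \cite{MM10,BCCK}. We are not aware of an earlier general proof of it, or of part (2). That $\cH$ is free of rank $|W|$ over $R$ was conjectured in \cite{BMR} and is already a theorem, obtained case by case by many authors (see \cite{Eti2,Tsu}). Our argument gives a uniform proof.
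\medskip

\textsf{Comparison with work of Sroka \cite{Sro} and Venkov \cite{Ven}.} Sroka replaces the action of a group on a contractible space by an acyclic complex of modules, his cellular Davis complex. We do the same for the action of $W$ on the unit sphere $S\subset V$. For Coxeter groups, the length function provides such complexes \cite{LS}. A complex reflection group has no comparable length function, and we use the Riemannian length of paths in $S$ instead. We define a sheaf of bimodules $\cF$ on $S/W$ whose stalks are the bimodules $\End_{\cH'}(\cH)$, for $\cH'$ a proper parabolic subalgebra. Its cellular cochain complex plays the role of the Davis complex.

\begin{thmd}
The bimodule $H^k(S/W,\cF)$ is isomorphic to $\cH$ for $k=0$ and $k=2r-1$, and is zero otherwise.
\end{thmd}

This gives $\cH$ an Euler class $z_r$. The other $z_i$ are fundamental classes of the strata of $V/W$, and they replace the Chern classes in Venkov's proof.

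Several other ideas are borrowed. We treat Hecke algebras as local objects on an orbifold following Etingof \cite{Eti1}, and constructible sheaves were applied to their flatness by Etingof--Rains \cite{ER}. A different Morse-theoretic model of Hecke algebras appears in \cite{HKTY}. Our inductions are linear versions of Birkhoff's curve shortening, of the link criterion in metric geometry \cite{BrH}, and of the method of descending links \cite{BB}.
\medskip

\noindent\textbf{Outline.} Section~\ref{sec:hecke} fixes definitions. In Section~\ref{sec:geodesics} we show that geodesics form a basis of $\cH$, and deduce Theorem C. Section~\ref{sec:sphere} proves the vanishing part of Theorem D. Section~\ref{sec:classes} completes its proof and constructs the classes $z_i$. Theorems A and B are proved in Section~\ref{sec:proofs}.

\section{Hecke algebras}\label{sec:hecke}

Our inductions lower the real dimension one step at a time, so we allow a real trivial summand.

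\begin{definition}
A \emph{reflection pair} $(E,G)$ is a Euclidean space $E=V\oplus\mathbb R^m$ of dimension at least $2$, with a finite unitary reflection group $G$ of $V$ acting trivially on $\mathbb R^m$. A \emph{mirror} $A\subset E$ is the fixed space of a reflection. It has real codimension $2$, and its pointwise stabiliser is cyclic of order $e_A$. A point or path is \emph{regular} if it avoids all mirrors. A superscript $\reg$ denotes the regular part of a set.
\end{definition}

By Steinberg's theorem \cite{Ste}, the stabiliser $G_c$ of a point $c$ is generated by the reflections fixing $c$. Such subgroups are called \emph{parabolic}. In particular $G$ acts freely on $E^\reg$. A \emph{meridian} of $A$ is a loop in $E^\reg/G$ that runs close to a general point of $A$, turns about $A$ through the angle $+2\pi/e_A$, and returns the same way.

\begin{definition}[\cite{BMR}]\label{hecke}
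For each mirror $A$ choose a monic polynomial $f_A\in R[T]$ of degree $e_A$ with $f_A(0)\in R^\times$, depending only on the orbit of $A$. The \emph{Hecke category} $\cH_G$ is the $R$-linear span of the fundamental groupoid of $E^\reg/G$, modulo the relations $f_A(\sigma)=0$ for all meridians $\sigma$ of all mirrors $A$. Given a regular base point $x$, the \emph{Hecke algebra} is $\cH=\cH_G(x,x)$. It is a quotient of the group algebra of the \emph{braid group} $B=\pi_1(E^\reg/G,x)$.
\end{definition}

Thus $\cH_G(p,q)$ is spanned by the regular paths in $E$ from $p$ to a point of the orbit $Gq$. Paths are piecewise smooth and are composed from left to right. An \emph{$\cH_G$-module} is a local system $N$ of $R$-modules on $E^\reg/G$ whose parallel transport factors through $\cH_G$. An example is $\cP=\cH_G(x,-)$, and $\Hom(\cP,N)=N_x$ by Yoneda's lemma.

We need one fact about these algebras. It comes from the monodromy of the Knizhnik--Zamolodchikov connection, which bounds the generic rank from below.

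\begin{theorem}[{\cite[\S4]{BMR}, see also \cite[\S2]{Mar}}]\label{bmr}
Let $R$ be the universal ring of parameters, that is, the polynomial ring over $\mathbb Z$ in the coefficients of the $f_A$ with the $f_A(0)$ inverted. If $|G|$ elements span $\cH$ over $R$, then they form a basis.
\end{theorem}

Let $S\subset E$ be the unit sphere, with its angular metric $d$. For $q\neq-p$ we write $[p,q]$ for the shortest arc from $p$ to $q$. Fix $c\in S$, and let $S_c$ be the unit sphere of $c^\perp$. Every $p\neq\pm c$ in $S$ has a \emph{direction} $\xi p\in S_c$, its normalised projection to $c^\perp$. The law of cosines reads
\begin{equation}\label{cos}
d(p,q)=D\big(d(c,p),\,d(c,q),\,d(\xi p,\xi q)\big),
\end{equation}
where $\cos D(a,b,\theta)=\cos a\cos b+\sin a\sin b\cos\theta$. For $0<a,b<\pi$, the function $D$ is strictly increasing in $\theta\in[0,\pi]$.

An open ball $U_c\subset S$ about $c$ is \emph{small} if its radius is less than $\pi/4$, it meets only mirrors through $c$, and it is disjoint from $gU_c$ for $g\notin G_c$. Then $U_c/G_c$ is an open subset both of $S/G$ and of $S/G_c$.

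\begin{observation}\label{local}
Let $U_c$ be small. A linear relation between regular paths in $U_c$ that holds in $\cH_{G_c}$ also holds in $\cH_G$. The restriction of an $\cH_G$-module to $U_c^\reg/G_c$ extends to an $\cH_{G_c}$-module. If $G_c\neq1$, then $(c^\perp,G_c)$ is a reflection pair, and $\xi$ induces an equivalence from $\cH_{G_c}$ to its Hecke category.
\end{observation}

\begin{proof}
The inclusion of $U_c^\reg$ in the $G_c$-regular part of $E$ is an equivariant homotopy equivalence. If $G_c\neq1$, so is the projection of the latter to $S_c^\reg$. Every meridian for $G_c$ is conjugate to one close to $c$, and that one is also a meridian for $G$.
\end{proof}

In particular the Hecke algebra of $G_c$ maps to that of $G$. This is the map meant in Theorem C(2).

\section{Geodesic bases and the symmetrising trace}\label{sec:geodesics}

\subsection{The geodesic basis}
Call a pair $(p,q)$ of points of $S$ \emph{generic} if, for every $g\in G$, the vectors $p$ and $gq$ span a plane that meets each mirror only in $0$. The whole great circle through $p$ and $gq$ is then regular. For fixed regular $p$, genericity holds for all $q$ outside finitely many proper linear subspaces.

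\begin{theorem}\label{basis}
Let $(E,G)$ be a reflection pair and let $(p,q)$ be generic.
\begin{enumerate}
\item A regular path of length $t$ in $S$ from $p$ to $Gq$ is, in $\cH_G(p,q)$, a linear combination of the arcs $[p,gq]$ with $d(p,gq)\leq t$.
\item The arcs $[p,gq]$, $g\in G$, form a basis of $\cH_G(p,q)$.
\end{enumerate}
\end{theorem}

The induction passes through the following local form of (1).

\begin{lemma}\label{localbasis}
Let $U_c$ be small. Assume that $G_c=1$, or that Theorem~\ref{basis}(1) holds for $(c^\perp,G_c)$. Let $(p,q)$ be a generic pair in $U_c$. Then a regular path $\gamma$ of length $t$ in $U_c$ from $p$ to $q$ is a linear combination of the arcs $[p,hq]$ with $h\in G_c$ and $d(p,hq)\leq t$.
\end{lemma}

\begin{proof}
If $G_c=1$, then $\gamma$ is homotopic to $[p,q]$ in $U_c=U_c^\reg$. Otherwise $c$ is not regular, the pair $(\xi p,\xi q)$ is generic for $(c^\perp,G_c)$, and $\xi$ maps $[p,hq]\subset U_c$ onto $[\xi p,h\xi q]$. Let $\theta$ be the length of $\xi\gamma$. By the assumption and Observation~\ref{local}, $\gamma$ is a combination of the arcs $[p,hq]$ with $d(\xi p,h\xi q)\leq\min(\theta,\pi)$. By \eqref{cos}, it remains to see that
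$$D\big(d(c,p),d(c,q),\min(\theta,\pi)\big)\leq t.$$
Let $\theta(u)$ be the length of $\xi\gamma$ up to time $u$, and put $\kappa=\min(1,\pi/\theta)$. The path in the round $2$-sphere with polar coordinates $\big(d(c,\gamma(u)),\kappa\theta(u)\big)$ has length at most $t$. The distance between its endpoints is the left-hand side.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{basis}]
The case $G=1$ is trivial, so let $G\neq1$. Then $E^\reg$ deformation retracts onto $S^\reg$. Hence (1) and Theorem~\ref{bmr} give (2) over the universal ring, and base change gives it over $R$. We prove (1) by induction on $\dim E$.

Let $E=\mathbb C$ and $|G|=e$. Homotopy classes of paths are indexed by their total angle $\theta$, which ranges over a coset of $\frac{2\pi}e\mathbb Z$ not containing $\pm\pi$. A path has length at least $|\theta|$. The Hecke relation involves $e+1$ consecutive classes, and both extreme coefficients are units. If $|\theta|>\pi$, it therefore expresses the class $\theta$ through classes with smaller $|\theta|$. The classes with $|\theta|<\pi$ are the arcs $[p,gq]$.

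Now let $\dim E\geq3$, so that Lemma~\ref{localbasis} holds at every $c$. Fix $t$. Call a regular path in $S$ from $p$ to $Gq$ \emph{bad} if it is not in the span of the arcs $[p,gq]$ of length at most $t$. Suppose that there is a bad path of length at most $t$. Let $\ell$ be the infimum of the lengths of bad paths, so that $0<\ell\leq t$. A \emph{minimising sequence} is a sequence of bad paths $\gamma_n$ whose lengths tend to $\ell$ and which, parametrised with constant speed, converge uniformly to a broken geodesic of length $\ell$.

By inserting short detours, we can move finitely many interior points of a regular path into generic position with respect to each other and to the endpoints. This preserves the homotopy class and costs arbitrarily little length. We do so without comment when applying Lemma~\ref{localbasis}.

\emph{Step 1: minimising sequences exist.} Take bad paths whose lengths tend to $\ell$. The cover of $S$ by small balls has a Lebesgue number. So there is a $k$ such that each of these paths can be cut into $k$ pieces, each lying in a small ball. Apply Lemma~\ref{localbasis} to each piece and multiply out. This writes the path as a combination of broken geodesics that are no longer, with $k$ edges of length less than $\pi/2$. One of them is bad. Now pass to a subsequence along which the vertices converge.

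\emph{Step 2: corners can be removed.} Suppose that the limit $\gamma$ of a minimising sequence has a corner at the point $c$. Let $m^-$ and $m^+$ be the points of $\gamma$ at arc length $\delta$ before and after it. We take $\delta$ so small that the subpath between them lies in a small ball $U_c$ and contains no other corner. Let $m_n^\pm\to m^\pm$ be the corresponding points of $\gamma_n$.

For $h\in G_c$, let $\gamma_n^h$ be the path that follows $\gamma_n$ up to $m_n^-$, then $[m_n^-,hm_n^+]$, and then the $h$-translate of the remainder of $\gamma_n$. For large $n$, Lemma~\ref{localbasis} shows that $\gamma_n$ is a combination of the $\gamma_n^h$. So there is an $h$ such that $\gamma_n^h$ is bad for infinitely many $n$. The lengths of these paths tend to
$$\ell-2\delta+d(m^-,hm^+),$$
and hence $d(m^-,hm^+)\geq2\delta$. Both points are at distance $\delta$ from $c$, so $c$ is the midpoint of $[m^-,hm^+]$. We obtain a minimising sequence whose limit follows $\gamma$ up to $c$ and $h\gamma$ afterwards, and has one corner fewer.

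\emph{Step 3: conclusion.} We may now assume that the limit $\gamma$ has no corners. It then runs along the great circle through $p$ and some $gq$, so it is regular. Therefore $\gamma_n$ is homotopic to $\gamma$ in $S^\reg$ for large $n$, and $\gamma$ is bad. If $\ell<\pi$, then $\gamma$ is an arc $[p,gq]$ of length at most $t$, which is not bad. Genericity excludes $\ell=\pi$. If $\ell>\pi$, then $\gamma$ has a conjugate point in its interior, because $\dim S\geq2$. So there are shorter paths with the same endpoints arbitrarily close to $\gamma$. They are bad as well, contradicting the definition of $\ell$.
\end{proof}

From now on Lemma~\ref{localbasis} holds unconditionally.

\subsection{Restriction to parabolic subalgebras}
We next describe the basis near a pair that is not generic.

\begin{lemma}\label{near}
Let $x$ and $m\neq\pm x$ be regular points of $S$. There are $\eta>0$ and $\omega\in\cH_G(x,m)$ with the following property. Every regular path from $x$ to $m$ that is uniformly close enough to $[x,m]$ is a scalar multiple of $\omega$ plus a combination of paths of length at most $d(x,m)-\eta$.
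\end{lemma}

\begin{proof}
Since $x$ is regular, $[x,m]$ contains only finitely many non-regular points $b$. Choose disjoint subarcs $[b^-,b^+]$ of length $2\delta$, centred at these points and lying in small balls $U_b$. A regular path close to $[x,m]$ is homotopic to one that agrees with $[x,m]$ outside these subarcs and joins each $b^-$ to $b^+$ inside $U_b$.

Choose $b'$ within a small distance $\varepsilon$ of $b^+$ such that $(b^-,b')$ is generic. By Lemma~\ref{localbasis}, the piece in $U_b$ is a combination of the paths $[b^-,hb'][hb',hb^+]$ with $h\in G_b$. Such a path has length at most $d(b^-,hb^+)+2\varepsilon$. If $h\neq1$, then $hb^+\neq b^+$, and so $d(b^-,hb^+)<2\delta$. Multiply out, and let $\omega$ be the path in which every $h$ is $1$. If $\varepsilon$ is small, the finitely many other paths are all shorter than $[x,m]$.
\end{proof}

Fix a regular point $x\in S$, put $\cP=\cH_G(x,-)$, and call $p$ \emph{generic} if $(x,p)$ is. Regard a point $y\in S/G$ as an orbit in $S$, and take small balls $U_c$, $c\in y$, of a common radius. All the quotients $U_c/G_c$ are identified with one neighbourhood $U$ of $y$. Let $\cP_c$ be the restriction of $\cH_{G_c}(x,-)$ to $U^\reg=U_c^\reg/G_c$. For generic $p\in U_c$, write $[x,p]_c$ for the class of the arc $[x,p]$ in $\cP_c$. As $p$ runs through a generic $G$-orbit, these classes form a basis of the corresponding fibre of $\bigoplus_c\cP_c$, by Theorem~\ref{basis}.

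\begin{proposition}\label{split}
If the radius is small enough, there is an isomorphism of local systems $\Phi\colon\bigoplus_{c\in y}\cP_c\to\cP|_{U^\reg}$ such that, for all $c\in y$ and all generic $p\in U_c$,
\begin{equation}\label{tri}
\Phi^{-1}[x,p]\ \in\ R^\times\cdot[x,p]_c+\bigoplus_{d(x,c')<d(x,c)}\cP_{c'}.
\end{equation}
\end{proposition}

\begin{proof}
First let $c\neq\pm x$. Choose an interior point $m$ of $[x,c]$ in $U_c$. The arc $[x,m]$ meets no mirror through $c$, since such a mirror would contain $x$. So $m$ is regular, and $[x,m]$ is an isomorphism in $\cH_{G_c}$. Take $\omega$ and $\eta$ from Lemma~\ref{near}. By Observation~\ref{local}, there is a morphism $\Phi\colon\cP_c\to\cP|_{U^\reg}$ sending $[x,m]\beta$ to $\omega\beta$ for every regular path $\beta$ in $U_c$ that starts at $m$.

For generic $p$ close to $c$, let $m'\in[x,p]$ satisfy $d(x,m')=d(x,m)$, and put
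$$\alpha=[x,m'][m',m],\qquad\beta=[m,m'][m',p].$$
Then $[x,p]=\alpha\beta$. As $p\to c$, the path $\alpha$ tends to $[x,m]$ and the length of $\beta$ tends to $d(m,c)$. For $p$ close enough to $c$ we therefore have $\alpha=[x,m]$ in $\cH_{G_c}$, so that $\Phi[x,p]_c=\omega\beta$. By Lemma~\ref{near}, $[x,p]$ is then a multiple of $\Phi[x,p]_c$ plus a combination of paths of length at most $d(x,c)-\eta/2$.

Shrink the balls so that this holds throughout each $U_c$, and so that their radius is less than each $\eta/2$. By Theorem~\ref{basis}(1), the shorter paths are combinations of arcs $[x,p']$ with $p'\in U_{c'}$ and $d(x,c')<d(x,c)$.

If $c=\pm x$, then $U=U^\reg$ is a ball and $\cP_c$ is constant of rank one. In this case choose one generic $p_0\in U_c$ and put $\Phi[x,p_0]_c=[x,p_0]$. For $c=x$ the same equation then holds for all generic $p\in U_c$.

Induction on $d(x,c)$ now gives
$$[x,p]\in R\cdot\Phi[x,p]_c+\sum_{d(x,c')<d(x,c)}\Phi(\cP_{c'}),$$
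except possibly when $c=-x$ and $p\neq p_0$. So $\Phi$ is surjective on some generic fibre. Both sides are free of rank $|G|$ and $U^\reg$ is connected, so $\Phi$ is an isomorphism. The excepted case follows, because all other points of $y$ are closer to $x$ than $-x$ is. Finally, the diagonal entries of an invertible triangular matrix are units.
\end{proof}

\subsection{Proof of Theorem C}
Let $(E,G)=(V,W)$. The trace will be the coefficient of the longest geodesic. For regular $x\in S$, put $\eta(x)=\min_{w\neq1}d(x,wx)$. Let $J_x\subset\cH_W(x,-x)$ be the span of the paths in $S$ of length less than $\pi$.

\begin{lemma}\label{antipode}
The module $J_x$ has a basis $(b_w)_{w\neq1}$, where $b_w$ is a path from $x$ to $-wx$ of length less than $\pi-\eta(x)/2$. Adjoining any regular half great circle from $x$ to $-x$ gives a basis of $\cH_W(x,-x)$.
\end{lemma}

\begin{proof}
Let $q$ be generic with $\varepsilon=d(q,-x)<\eta(x)/4$. By Theorem~\ref{basis}(2), the paths $b_w(q)=[x,wq][wq,-wx]$ form a basis. The path $b_1(q)$ is a half great circle. The others have length at most $\pi-\eta(x)+2\varepsilon<\pi-\eta(x)/2$. Let $J(q)\subset J_x$ be their span.

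Every path of length less than $\pi-2\varepsilon$ lies in $J(q)$. Indeed, after appending $[-x,q]$ it is shorter than $[x,q]$, and Theorem~\ref{basis}(1) applies. In particular $J(q')\subset J(q)$ for any other choice $q'$, so $J(q)$ is independent of $q$. Letting $q\to-x$ shows that $J(q)=J_x$. A regular half great circle can be approximated by paths $b_1(q)$, so it is homotopic to one of them.
\end{proof}

Let $h_x$ be the regular path $s\mapsto e^{-is}x$, $0\leq s\leq\pi$. Define $\lambda_x\colon\cH_W(x,-x)\to R$ by $\lambda_x(J_x)=0$ and $\lambda_x(h_x)=1$, and put
$$\tau_x(a)=\lambda_x(ah_x)\qquad\text{for }a\in\cH_W(x,x).$$
These forms depend only on the orbit of $x$.

\begin{proof}[Proof of Theorem C]
(1) Put $T_1=1$ and $T_w=b_wh_x^{-1}$ for $w\neq1$. These braids lift the elements of $W$, they form a basis by Lemma~\ref{antipode}, and $\tau_x(T_w)=\delta_{w,1}$.

Let $\gamma$ be a regular path in $S$ from $x$ to $x'$, and let $\gamma^-$ be its image under $v\mapsto-v$. The homotopy $e^{-is}\gamma(u)$ shows that $h_x\gamma^-=\gamma h_{x'}$. So the map $a\mapsto\gamma^{-1}a\gamma^-$ sends $h_x$ to $h_{x'}$. If $\gamma$ is shorter than $\eta(x)/4$, it also sends $J_x$ into $J_{x'}$, by Lemma~\ref{antipode}. Hence
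\begin{equation}\label{flat}
\tau_{x'}(\gamma^{-1}a\gamma)=\tau_x(a)
\end{equation}
for short $\gamma$, and by subdivision for all $\gamma$. Taking $x'\in Wx$, we see that $\tau_x$ is invariant under conjugation by $B$. As $B$ spans $\cH$, this gives $\tau_x(ab)=\tau_x(ba)$.

Choose a generic $q$ for which the distances $d(x,wq)$ are distinct. Consider the bases $\mu_w=[x,wq]$ of $\cH_W(x,q)$ and $\nu_w=[wq,-x]$ of $\cH_W(q,-x)$. The path $\mu_w\nu_{w'}$ has length $\pi+d(x,wq)-d(x,w'q)$. So $\lambda_x(\mu_w\nu_{w'})=0$ if $d(x,wq)<d(x,w'q)$. The path $\mu_w\nu_w$ is a regular half great circle, so $\lambda_x(\mu_w\nu_w)$ is a unit. The pairing $(\mu,\nu)\mapsto\lambda_x(\mu\nu)$ is therefore perfect. Substituting $\mu=a\mu_1$ and $\nu=\mu_1^{-1}bh_x$ turns it into $(a,b)\mapsto\tau_x(ab)$.

(2) Let $P=W_c\neq1$ with $c\in S$; the remaining cases are trivial. Taking a fibre in Proposition~\ref{split} shows that $\cH$ is a free right module of rank $[W:P]$ over the Hecke algebra of $P$. Reversal of paths is an anti-isomorphism onto the Hecke algebra defined by the reciprocal polynomials, which gives freeness on the left.

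Let $V_P=(V^P)^\perp$ and let $v$ be a $P$-regular unit vector in $V_P$. By \eqref{flat} we may take $x=\cos\rho\cdot c+\sin\rho\cdot v$ with $\rho$ small. Let $\beta\colon[0,\pi]\to V_P$ be a $P$-regular path of unit vectors from $v$ to $-Pv$, with constant speed and length $\ell$. Put
$$\hat\beta(s)=\cos\rho\cdot e^{-is}c+\sin\rho\cdot\beta(s).$$
This path is $W$-regular. In $S^\reg/W$ it is homotopic to the copy of $\beta$ near $c$ followed by a fixed path. So $\beta\mapsto\hat\beta$ defines a map $\cH_P(v,-v)\to\cH_W(x,-x)$ of left modules over $\cH_P(v,v)$. It sends $h_v$ to $h_x$. It sends $J_v$ into $J_x$, because $\hat\beta$ has length $(\pi^2\cos^2\rho+\ell^2\sin^2\rho)^{1/2}$. Hence $\tau_x$ restricts to $\tau_v$.

(3) The full twist is the loop $e^{is}x$, $0\leq s\leq2\pi$. So $\varpi h_x$ is the half circle $h^+(s)=e^{is}x$, and $\tau(\varpi)=\lambda_x(h^+)$ is a unit. Reversal of paths followed by $v\mapsto-v$ induces a $*$-semilinear automorphism of $\cH_W(x,-x)$. It preserves $J_x$, sends $h_x$ to $h^+$, and sends $\beta^{-1}h_x$ to $h^+\beta^-=\beta h^+$. Applying it to the congruence $\beta^{-1}h_x\equiv\tau(\beta^{-1})h_x$ modulo $J_x$ gives
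$$\beta\varpi h_x\equiv\tau(\beta^{-1})^*\,\varpi h_x\pmod{J_x}.$$
Now apply $\lambda_x$.
\end{proof}

\section{Finiteness theorems for the cohomology of Hecke algebras}

We use standard sheaf theory as in \cite{KS}. In particular we use proper base change, and the following fact: if a sheaf on the cone over a compact space is pulled back from that space away from the apex, then its cohomology is its stalk at the apex, placed in degree $0$.

\subsection{The sheaf of a Hecke algebra on the sphere}\label{sec:sphere}
Let $(E,G)$ be a reflection pair, $x\in S$ a regular point, $\cP=\cH_G(x,-)$, and $N$ an $\cH_G$-module.

\begin{definition}
Let $\cF_N$ be the sheaf on $S/G$ whose sections over $U$ are the morphisms of local systems $\cP|_{U^\reg}\to N|_{U^\reg}$. A germ $\phi$ at $y$ \emph{vanishes at} $c\in y$ if $\phi([x,p])=0$ for all generic $p\in S$ near $c$. For $0<t<\pi$, let $\cK^t\subset\cF_N$ consist of the germs that vanish at every $c\in y$ with $d(x,c)\leq t$. Put $\cF^t=\cF_N/\cK^t$.
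\end{definition}

The global sections of $\cF_N$ are $N_x$. Membership in $\cK^t_y$ is an open condition in $(y,t)$. So $\cK^t$ is a subsheaf, and the $\cF^t$ are the slices of a quotient $\cG$ of the pullback of $\cF_N$ to $S/G\times(0,\pi)$.

For a group algebra, $\cF^t$ is the direct image of the constant sheaf on the closed ball of radius $t$ about $x$. We will show that in general it still has the cohomology of a ball. The tool is a standard deformation lemma.

\begin{lemma}\label{deform}
Let $Y$ be a compact polyhedron, $I$ an open interval, $\cG$ a sheaf on $Y\times I$, and $f$ the projection to $I$. Suppose that for every $(y,t)$, the point $y$ has arbitrarily small compact neighbourhoods $C$ such that $\mathbf Rf_*(\cG|_{C\times I})$ has constant cohomology sheaves near $t$. Then $\mathbf Rf_*\cG$ has constant cohomology sheaves.
\end{lemma}

\begin{proof}
Let $I'\subset I$ be either of the two closed half-intervals with endpoint $t$. The cohomology of the stalk of $\RG_{Y\times I'}\cG$ at $(y,t)$ is the colimit of the groups $H^\star(C\times J,C\times(J\setminus I');\cG)$, over neighbourhoods $C$ as above and open intervals $J\ni t$. These groups vanish for small $J$. By proper base change, $(\RG_{I'}\mathbf Rf_*\cG)_t=0$. So the microsupport of $\mathbf Rf_*\cG$ lies in the zero section, which implies the claim \cite[Proposition 5.4.5]{KS}.
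\end{proof}

\begin{proposition}\label{balls}
The natural map $N_x\to\RG(S/G,\cF^t)$ is an isomorphism for $0<t<\pi$.
\end{proposition}

\begin{proof}
Suppose first that the closed ball $K\subset S$ of radius $t$ about $x$ is regular. The class $[x,p]$ is then locally constant for $p$ near $K$. By Theorem~\ref{basis}(2), evaluation on these arcs identifies $\cF^t$ with the direct image of the pullback of $N$ to $K$. Since $K$ is contractible, the claim follows. This covers small $t$, and all $t$ if $\dim E=2$.

We proceed by induction, with $\dim E\geq3$. It suffices to verify the hypothesis of Lemma~\ref{deform} for $\cG$. The map from the constant sheaf $N_x$ to $\mathbf Rf_*\cG$ is then an isomorphism everywhere, since it is one for small $t$. So fix $(y,t)$.

\emph{Step 1: reduction to a stabiliser.} Take $U$ as in Proposition~\ref{split}. Shrink it so that, for $t'$ near $t$, the ball $U_c$ lies inside the ball of radius $t'$ about $x$ if $d(x,c)<t$, and outside it if $d(x,c)>t$. Use $\Phi$ to write a germ of $\cF_N$ at a point of $U$ as $\phi=(\phi_c)_{c\in y}$, with $\phi_c\colon\cP_c\to N$. By \eqref{tri}, $\phi$ lies in $\cK^{t'}$ if and only if the following two conditions hold.
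\begin{itemize}
\item If $d(x,c)<t$, then $\phi_c=0$.
\item If $d(x,c)=t$, then $\phi_c$ lies in the subsheaf $\cK^{t'}$ defined for the group $G_c$.
\end{itemize}
Here $N|_{U^\reg}$ is extended to an $\cH_{G_c}$-module by Observation~\ref{local}. It makes no difference whether the vanishing of $\phi_c$ is tested on $G$-generic or on $G_c$-generic points. Indeed, the former are dense, and $[x,p]_c$ is locally constant on the latter.

Near $(y,t)$, the sheaf $\cG$ is therefore the direct sum over $c\in y$ of the analogous sheaves for the groups $G_c$. If $d(x,c)\neq t$, the summand is zero or is pulled back from $U$, and it satisfies the hypothesis. So we may assume that $G$ fixes $c$, that $y=\{c\}$ and that $d(x,c)=t$.

\emph{Step 2: the local computation.} Let $C_s\subset S/G$ be the image of the closed ball of radius $s$ about $c$. Let $0<\rho<\min(t,\pi-t)$. It suffices to prove that
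\begin{equation}\label{lens}
N_x\to\RG(C_\rho,\cF^{t'})\quad\text{is an isomorphism if }s_0:=|t'-t|<\rho.
\end{equation}
If $G=1$, then $\cF^{t'}|_{C_\rho}$ is a constant sheaf on the intersection of two round balls whose boundaries cross. This intersection is contractible.

Let $G\neq1$, and let $\varrho\colon C_\rho\to[0,\rho]$ be the distance from $c$. Away from $\pm c$, the sheaf $\cF_N$ is pulled back along $\xi$ from the corresponding sheaf for $(c^\perp,G)$ with base point $\xi x$. Under this identification $[x,p]$ becomes $[\xi x,\xi p]$. We have $D(t,s,0)=t-s$ and $D(t,s,\pi)=t+s$. So for $s_0<s\leq\rho$ there is a unique $\theta\in(0,\pi)$ with $D(t,s,\theta)=t'$. By \eqref{cos}, the restriction of $\cF^{t'}$ to $\varrho^{-1}(s)\cong S_c/G$ is the sheaf $\cF^\theta$ of the pair $(c^\perp,G)$.

By induction and proper base change, the map from the constant sheaf $N_x$ to $\mathbf R\varrho_*\cF^{t'}$ is an isomorphism over $(s_0,\rho]$. Its cone is thus supported on $[0,s_0]$, and it is enough to prove \eqref{lens} with $C_{s_0}$ in place of $C_\rho$.

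If $t'\geq t$, then $\cF^{t'}=\cF_N$ on the cone $C_{s_0}$, and the cohomology is the stalk $N_x$ at its apex. If $t'<t$, then the closed balls of radius $s_0$ about $c$ and of radius $t'$ about $x$ meet in a single point $m\in[x,c]$. The arc $[x,m]$ is regular. Evaluation on it identifies $\cF^{t'}|_{C_{s_0}}$ with the skyscraper sheaf $N_m\cong N_x$. This proves \eqref{lens}.
\end{proof}

\begin{theorem}\label{sphere}
We have $H^k(S/G,\cF_N)=0$ unless $k=0$ or $k=\dim S$.
\end{theorem}

\begin{proof}
Take $t$ close to $\pi$. The open ball of radius $\pi-t$ about $-x$ is then regular and embeds in $S/G$; call its image $O$. By Theorem~\ref{basis}(2), $\cK^t$ vanishes outside $O$. By Proposition~\ref{split}, its restriction to $O$ is the sheaf of morphisms $\cP_{-x}\to N$, which is constant. So the cohomology of $\cK^t$ is the compactly supported cohomology of an open ball, and is concentrated in degree $\dim S$. The cohomology of $\cF^t$ is concentrated in degree $0$ by Proposition~\ref{balls}.
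\end{proof}

\subsection{Characteristic classes}\label{sec:classes}
We return to $(V,W)$ and put $X=V/W$. Let $\cL$ be the local system on $X^\reg$ with fibres $\End_R(\cP_p)$, and let $\cF$ be its underived direct image on $X$. This is a sheaf of algebras, and its restriction to $S/W$ is $\cF_\cP$. Since $X$ is a cone,
\begin{equation}\label{global}
\RG(X,\cF)=\End(\cP)=\cH.
\end{equation}
In particular $\cF$ is a sheaf of $\cH$-bimodules.

The \emph{rank} of a point of $X$ is $\dim V_P$, where $P$ is the stabiliser of a lift and $V_P=(V^P)^\perp$. Let $X_i$ be the closed set of points of rank at least $i$, and let $Y_i=X_i\setminus X_{i+1}$.

A point $y\in Y_i$ with $i\geq1$ has a neighbourhood $U$ that is the product of a ball in $V^P$ with the cone over its \emph{link} $L_y$, the quotient by $P$ of a small sphere in $V_P$. The set $X_i\cap U$ is the ball times the apex, and $\cF|_U$ is pulled back from the cone. This gives an exact triangle
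\begin{equation}\label{link}
(\RG_{X_i}\cF)_y\to\cF_y\to\RG(L_y,\cF).
\end{equation}
We write $\underline H^k_{X_i}(\cF)$ for the cohomology sheaves of $\RG_{X_i}\cF$.

\begin{proposition}\label{thom}
Let $i\geq1$. On $Y_i$, the sheaf $\underline H^k_{X_i}(\cF)$ vanishes for $k\neq2i$, and $\underline H^{2i}_{X_i}(\cF)$ is isomorphic to $\cF$ as a sheaf of $\cF$-bimodules.
\end{proposition}

\begin{proof}
Let $y$ and $U$ be as above, and let $p\in U^\reg$. Let $\cH'\subset\cH_W(p,p)$ be the span of the loops in $U^\reg$. By Theorem C, this is the Hecke algebra of $P$, the restriction of $\tau_p$ is a symmetrising form on it, and $\cP_p$ is a free right $\cH'$-module. Thus $\cF|_{L_y}$ is a finite sum of sheaves $\cF_N$ for the pair $(V_P,P)$. By definition of $\cF$, the map $\cF_y\to H^0(L_y,\cF)$ is bijective. Now Theorem~\ref{sphere} and \eqref{link} give the vanishing statement.

The non-regular part of $L_y$ is empty or has dimension at most $2i-3$. So Poincar\'e duality, for the complex orientation, gives
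$$\underline H^{2i}_{X_i}(\cF)_y=H^{2i-1}(L_y,\cF)=H_c^{2i-1}(L_y^\reg,\cL)=H_0(U^\reg,\cL).$$
This is the module of coinvariants of $\pi_1(U^\reg,p)$ on $\End_R(\cP_p)$. The module of invariants is $\cF_y=\End_{\cH'}(\cP_p)$. For dual bases $(b)$, $(b^\vee)$ of $\cH'$, define
$$\Nm(\phi)(v)=\sum_b\phi(vb)\,b^\vee .$$
For $a\in\cH'$ we have $\sum ab\otimes b^\vee=\sum b\otimes b^\vee a$ and $\sum ba\otimes b^\vee=\sum b\otimes ab^\vee$. Hence $\Nm$ induces a map from coinvariants to invariants, and this map is $\cF_y$-bilinear.

To see that it is bijective, we may by freeness replace $\cP_p$ with $\cH'$. Identify $\cH'\otimes_R\cH'$ with $\End_R(\cH')$ by sending $a'\otimes a$ to $v\mapsto\tau_p(va)a'$. The coinvariants become $\cH'\otimes_{\cH'}\cH'$, and $\Nm$ sends $a'\otimes a$ to left multiplication by $a'a$. This is a bijection onto $\End_{\cH'}(\cH')$.

The isomorphism just constructed depends only on the complex orientation and on the forms $\tau_p$. By \eqref{flat} it is independent of $p$. It does not change when $y$ moves in $Y_i\cap U$, because the subalgebras $\cH'$ do not. So these isomorphisms glue along $Y_i$.
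\end{proof}

Taking $y=0$ in Proposition~\ref{thom} and in \eqref{link} proves Theorem D.

Let $\cH^e=\cH\otimes_R\cH^{\mathrm{op}}$. As $\cH$ is free over $R$, a class $z\in\HH^k(\cH)$ is a morphism $\cH\to\cH[k]$ in the derived category $D(\cH^e)$. It acts on each object $C$ by $C\otimes^{\mathbf L}_\cH z\colon C\to C[k]$, naturally in $C$.

\begin{proposition}\label{classes}
For $1\leq i\leq r$ there is a class $z_i\in\HH^{2i}(\cH)$ such that, for every $y\in Y_i$, the cone of $z_i\colon\cF_y\to\cF_y[2i]$ is isomorphic to $\RG(L_y,\cF)[2i]$ in $D(\cH^e)$.
\end{proposition}

\begin{proof}
We work with sheaves of modules over $\Lambda=\cF\otimes_R\cH^{\mathrm{op}}$. Injective $\Lambda$-modules are flabby, so this does not affect cohomology or local cohomology. Let $u\colon X\setminus X_{i+1}\to X$ be the inclusion, and consider the triangle
$$\RG_{X_{i+1}}\cF\to\RG_{X_i}\cF\to\mathbf Ru_*u^*\RG_{X_i}\cF.$$
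By Proposition~\ref{thom}, the third term has no cohomology below degree $2i$. By descending induction on $i$, starting from $X_{r+1}=\emptyset$, neither has the second term. The same statement for $i+1$ shows that the first term has no cohomology below degree $2i+2$. Therefore
$$\underline H^{2i}_{X_i}(\cF)\cong u_*u^*\underline H^{2i}_{X_i}(\cF).$$
Restriction to $Y_i$, followed by the isomorphism of Proposition~\ref{thom}, is a map $u^*\cF\to u^*\underline H^{2i}_{X_i}(\cF)$. By adjunction it extends over $X$, and we obtain a morphism
$$\zeta_i\colon\cF\to\underline H^{2i}_{X_i}(\cF)\to\RG_{X_i}\cF[2i]\to\cF[2i]$$
in $D(\Lambda)$. At $y\in Y_i$ the first two arrows are isomorphisms on stalks. By \eqref{link}, the stalk of $\zeta_i$ at $y$ has the required cone.

It remains to show that $\zeta_i=\cF\otimes^{\mathbf L}_\cH z_i$ for some $z_i$. Let $Q\to\cH$ be a projective bimodule resolution, and let $\cF\to\mathcal I$ be an injective resolution over $\Lambda$. The map $Q\to\cH$ is a homotopy equivalence of left modules, so $\cF\otimes_\cH Q\to\cF$ is a quasi-isomorphism. We have
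$$\Hom_\Lambda(\cF\otimes_\cH Q,\mathcal I)=\Hom_{\cH^e}(Q,\Gamma(X,\mathcal I)),$$
and $\cH\to\Gamma(X,\mathcal I)$ is a quasi-isomorphism by \eqref{global}. Hence $z\mapsto\cF\otimes^{\mathbf L}_\cH z$ is a bijection from $\HH^k(\cH)$ to $\Ext^k_\Lambda(\cF,\cF)$.
\end{proof}

\subsection{Proof of Theorems A and B}\label{sec:proofs}

\begin{proof}[Proof of Theorem A]
The classes $z_i$ have even degree, so they commute. Let $Z=R[z_1,\dots,z_r]$ be the polynomial ring, which is Noetherian. Fix $M$. For a bounded complex $C$ of bimodules, $\Ext^\star_{\cH^e}(C,M)$ is a graded $Z$-module that is bounded below. Call $C$ \emph{good} if this module is finitely generated. Shifts of good complexes are good, and if two terms of an exact triangle are good, then so is the third.

We show by induction on the rank $i$ of $y$ that every stalk $\cF_y$ is good. If $i=0$, then $\cF_y\cong\End_R(\cH)$ is a free bimodule of rank one, by Theorem C(1). Its Ext module is $M$ in degree $0$, so it is good.

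Let $i\geq1$. All points of $L_y$ have rank less than $i$. Choose a finite triangulation of $L_y$ compatible with the sets $Y_j$. Then $\cF$ is constant on each open simplex. Filtering by skeleta exhibits $\RG(L_y,\cF)$ as a finite iterated extension of shifts of stalks at points of $L_y$. So $\RG(L_y,\cF)$ is good. By Proposition~\ref{classes}, the quotient
$$\Ext^\star_{\cH^e}(\cF_y,M)\big/z_i\Ext^\star_{\cH^e}(\cF_y,M)$$
embeds, up to a shift, in $\Ext^\star_{\cH^e}(\RG(L_y,\cF),M)$. It is therefore finitely generated. Since $z_i$ has positive degree, the graded Nakayama lemma shows that $\cF_y$ is good.

The stalk at the origin is $\cF_0=\cH$, so $\HH^\star(\cH,M)$ is finitely generated over $Z$. For the last two statements take $M=\cH$ and $M=\Hom_R(N,N')$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The vector space $H_k(\cH,\one)$ is dual to $\Ext^k_\cH(\one,\one)$. The first claim thus follows from Theorem A and the Hilbert--Serre theorem.

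By the Gasch\"utz--Ikeda criterion \cite[\S7.1]{GP}, a module over a symmetric algebra is projective if and only if its identity map lies in the image of $\Nm$. On $\End_R(\one)$ the map $\Nm$ is multiplication by $s_\epsilon$. So $\one$ is projective exactly when $s_\epsilon\neq0$, and in that case the homology vanishes in positive degrees.

Suppose that every $z_i$ has nilpotent image in $\Ext^\star_\cH(\one,\one)$. The ring $Z$ acts on $\Ext^\star_\cH(\one,N')$ through this algebra. By Theorem A, $\Ext^\star_\cH(\one,N')$ is then finite-dimensional for every simple module $N'$. So $\one$ has finite projective dimension, and it is projective because $\cH$ is self-injective. Consequently, if $s_\epsilon=0$, some $z_i$ has non-nilpotent image. Its powers give non-zero classes in all degrees $2im$.
\end{proof}

\begin{thebibliography}{EHSST04}

\bibitem[BEM10]{BEM} D. Benson, K. Erdmann, A. Mikaelian, \emph{Cohomology of Hecke algebras}, Homology Homotopy Appl. 12 (2010).

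\bibitem[BB97]{BB} M. Bestvina, N. Brady, \emph{Morse theory and finiteness properties of groups}, Invent. Math. 129 (1997).

\bibitem[BCCK20]{BCCK} C. Boura, E. Chavli, M. Chlouveraki, K. Karvounis, \emph{The BMM symmetrising trace conjecture for groups $G_4$, $G_5$, $G_6$, $G_7$, $G_8$}, J. Symbolic Comput. 96 (2020).

\bibitem[BBRS25]{BBRS} R. Boyd, G. Boyde, O. Randal-Williams, R. J. Sroka, \emph{Even Temperley--Lieb algebras and the dga of planar loops}, arXiv:2511.08550.

\bibitem[BH24]{BH} R. Boyd, R. Hepworth, \emph{The homology of the Temperley--Lieb algebras}, Geom. Topol. 28 (2024).

\bibitem[BH99]{BrH} M. Bridson, A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BMM99]{BMM} M. Brou\'e, G. Malle, J. Michel, \emph{Towards spetses I}, Transform. Groups 4 (1999).

\bibitem[BMR98]{BMR} M. Brou\'e, G. Malle, R. Rouquier, \emph{Complex reflection groups, braid groups, Hecke algebras}, J. Reine Angew. Math. 500 (1998).

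\bibitem[EHSST04]{EHSST} K. Erdmann, M. Holloway, N. Snashall, \O. Solberg, R. Taillefer, \emph{Support varieties for selfinjective algebras}, K-Theory 33 (2004).

\bibitem[Eti17a]{Eti1} P. Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017).

\bibitem[Eti17b]{Eti2} P. Etingof, \emph{Proof of the Brou\'e--Malle--Rouquier conjecture in characteristic zero (after I. Losev and I. Marin--G. Pfeiffer)}, Arnold Math. J. 3 (2017).

\bibitem[ER08]{ER} P. Etingof, E. Rains, \emph{New deformations of group algebras of Coxeter groups, II}, Geom. Funct. Anal. 17 (2008).

\bibitem[Eve61]{Eve} L. Evens, \emph{The cohomology ring of a finite group}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem[GP00]{GP} M. Geck, G. Pfeiffer, \emph{Characters of finite Coxeter groups and Iwahori--Hecke algebras}, Oxford University Press, 2000.

\bibitem[Hep22]{Hep} R. Hepworth, \emph{Homological stability for Iwahori--Hecke algebras}, J. Topol. 15 (2022).

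\bibitem[HKTY]{HKTY} K. Honda, R. Krutowski, Y. Tian, T. Yuan, \emph{Morse theory of loop spaces and Hecke algebras}, preprint.

\bibitem[KS90]{KS} M. Kashiwara, P. Schapira, \emph{Sheaves on manifolds}, Springer, 1990.

\bibitem[Lin11]{Lin} M. Linckelmann, \emph{Finite generation of Hochschild cohomology of Hecke algebras of finite classical type in characteristic zero}, Bull. Lond. Math. Soc. 43 (2011).

\bibitem[LS05]{LS} M. Linckelmann, S. Schroll, \emph{A two-sided $q$-analogue of the Coxeter complex}, J. Algebra 289 (2005).

\bibitem[MM98]{MM98} G. Malle, A. Mathas, \emph{Symmetric cyclotomic Hecke algebras}, J. Algebra 205 (1998).

\bibitem[MM10]{MM10} G. Malle, J. Michel, \emph{Constructing representations of Hecke algebras for complex reflection groups}, LMS J. Comput. Math. 13 (2010).

\bibitem[Mar14]{Mar} I. Marin, \emph{The freeness conjecture for Hecke algebras of complex reflection groups, and the case of the Hessian group $G_{26}$}, J. Pure Appl. Algebra 218 (2014).

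\bibitem[NX17]{NX} D. K. Nakano, Z. Xiang, \emph{Support varieties for Hecke algebras}, arXiv:1712.02755.

\bibitem[Sro24]{Sro} R. J. Sroka, \emph{The homology of a Temperley--Lieb algebra on an odd number of strands}, Algebr. Geom. Topol. 24 (2024).

\bibitem[Ste64]{Ste} R. Steinberg, \emph{Differential equations invariant under finite reflection groups}, Trans. Amer. Math. Soc. 112 (1964).

\bibitem[Tsu20]{Tsu} S. Tsuchioka, \emph{BMR freeness for icosahedral family}, Exp. Math. 29 (2020).

\bibitem[Ven59]{Ven} B. B. Venkov, \emph{Cohomology algebras for some classifying spaces}, Dokl. Akad. Nauk SSSR 127 (1959).

\end{thebibliography}

\end{document}
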